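\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sU}{\mathsf U}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Si}{\mathring\Sigma}
\def\<{\langle}
\def\>{\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Instability of Yang-Mills hair]{Instability of static Yang-Mills hair without spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

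\begin{abstract}
We study static, purely magnetic Yang-Mills fields with compact gauge group. On the Schwarzschild exterior, every such field of finite energy, except a minimal monopole, is shown to be nonlinearly unstable. For the Einstein-Yang-Mills system we prove exponential linear instability in two classes. The first contains all nonabelian solitons and black holes whose metric equals, or is close to, that of a spherically symmetric solution. The second contains all nonvacuum $SU(2)$ solutions with a mirror symmetry acting nontrivially on the bundle, in particular the axially symmetric solutions of Kleihaus and Kunz.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General introduction}
A black hole can carry a static nonabelian Yang-Mills field. This is true for test fields on the Schwarzschild metric, and also for the Einstein-Yang-Mills system, which has solitons \cite{BM} and hairy black holes \cite{Bi1,SWY}; see the review \cite{VG}. Such hair is expected to be always unstable. Sudarsky and Wald gave a heuristic argument in this direction \cite{SW}, and Bizo\'n conjectured that a stable black hole is determined by its global charges \cite{Bi2}.

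The known results assume spherical symmetry. For $SU(2)$ test fields on Schwarzschild, unstable modes were computed in \cite{BRZ}, and H\"afner and Huneau \cite{HH} proved the nonlinear instability of a sequence $W_n$ of static solutions. For the coupled system, the instability of the $SU(2)$ solutions was found by Straumann and Zhou \cite{SZ}. Brodbeck and Straumann \cite{BS} treated general gauge groups, under a genericity assumption on the action of the rotations on the bundle.

Static hair need not be spherically symmetric. Kleihaus and Kunz \cite{KK1,KK2} found axially symmetric solitons and black holes numerically, and predicted that they are unstable. Further families were found in \cite{IKKW}. To our knowledge, instability had not been proved for any of them.

Here we settle the question for all static magnetic test fields on Schwarzschild. For the coupled system we remove the genericity assumption of \cite{BS} for magnetic solutions, extend the result to nearby geometries with no symmetry, and prove the prediction of Kleihaus and Kunz. Section \ref{S2} derives growth from a negative second variation of the energy. Sections \ref{S3} and \ref{S4} give two different constructions of a negative direction.

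\subsection{Static spacetimes}
Let $\Sigma=\R^3$ (the soliton case) or $\Sigma=\{y\in\R^3:|y|\ge1\}$ (the black hole case), with interior $\Si$. We consider metrics $-N^2dt^2+g$ on $\R\times\Si$, where $g$ and $N$ are smooth on $\Sigma$, $N>0$ on $\Si$, and
\begin{equation}\label{AF}
|\partial^k(g-\delta)|+|\partial^k(N-1)|\le C_k\<y\>^{-1-k},\qquad k\ge0 .
\end{equation}
In the black hole case the horizon $\partial\Sigma$ is assumed to be regular and nondegenerate. This means that in Gaussian coordinates $g=dz^2+g_z$, that $g_z$ and $N/z$ are smooth functions of $z^2$ and the angles, and that $N/z$ is a positive constant at $z=0$. We write $(g_j,N_j)\to(g,N)$ for smooth convergence on compact subsets of $\Sigma$, with constants in \eqref{AF} independent of $j$.

The optical metric $\hat g=N^{-2}g$ is complete on $\Si$. For the Schwarzschild metric, where $N^2=1-2m/r$, and for the subextremal Reissner-Nordstr\"om metrics, we have
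\begin{equation}\label{opt}
\hat g=dx^2+P^{-1}d\Omega^2,\qquad P=N^2/r^2,\qquad dx=N^{-2}dr,\quad x\in\R .
\end{equation}

\subsection{The Yang-Mills equations and their energy}
Let $G$ be a compact connected Lie group. We fix an invariant scalar product on its Lie algebra, which absorbs the coupling constants. Let $A$ be a smooth connection on a principal $G$-bundle over $\Si$, with curvature $F$. Put $B=*_gF$ and $\beta=*_{\hat g}F=NB$. We call $A$ a \emph{static field} if
\begin{equation}\label{YM}
d_A\beta=0 .
\end{equation}
Equivalently, $A$ is a time independent Yang-Mills field with zero electric part.

By conformal invariance, the Yang-Mills equations can be studied on $-dt^2+\hat g$. The conserved energy is $\int(|E|^2+|F|^2)\,dv_{\hat g}$, where $E$ is the electric field and the norms are those of $\hat g$. Its second variation at a static field is
\begin{equation}\label{Q}
Q(a)=\int\big(|d_Aa|_{\hat g}^2+\<F,[a\wedge a]\>_{\hat g}\big)dv_{\hat g}
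=\int N\big(|d_Aa|_g^2+\<F,[a\wedge a]\>_g\big)dv_g .
\end{equation}
We also write $Q$ for the associated bilinear form, and $C_0^\infty$ for compact support in $\Si$. Gauge invariance gives
\begin{equation}\label{gauge}
Q(d_A\xi,b)=0\qquad\text{for all smooth }\xi\text{ and all }b\in C_0^\infty .
\end{equation}

On a background \eqref{opt}, a \emph{monopole} is the pullback of a Yang-Mills connection on the round sphere. It is \emph{minimal} if this connection minimizes the Yang-Mills functional on its bundle over $S^2$. If $G$ is simply connected, minimal monopoles are flat.

\subsection{The Einstein-Yang-Mills equations}\label{SEYM}
A \emph{static solution} is a triple $(g,N,A)$ as above, with $A$ smooth up to $\partial\Sigma$ and $|\nabla_A^kF|=O(|y|^{-2-k})$ for all $k$, which satisfies \eqref{YM} and
\begin{equation}\label{EYM}
\Delta N=|B|^2N,\qquad \mathrm{Ric}=N^{-1}\nabla^2N+|B|^2g-2\<B\otimes B\> .
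\end{equation}
We call it \emph{bald} if it is Minkowski space with $F=0$, or a Schwarzschild or subextremal Reissner-Nordstr\"om black hole with a minimal monopole.

We use the Hamiltonian form of the equations, see \cite{SW}. Let $q=(h,a)$ be a perturbation of $(g,A)$. Let $p=(\pi,e)$ be the conjugate momentum, so that $e$ is a multiple of the linearized electric field. We denote the $L^2(dv_g)$ pairing by $(\cdot,\cdot)$. The linearization of $\mathcal V(g,A)=(2|F|^2-R_g)\,dv_g$ is $\sC q\,dv_g$, where
\begin{equation}\label{C}
\begin{gathered}
\sC q=-\dv\dv\big(h-(\tr h)g\big)+M\cdot h+4\<F,d_Aa\>,\\
M=\mathrm{Ric}+2\<B\otimes B\>-2|B|^2g .
\end{gathered}
\end{equation}
The static equations say that $\mathcal V=0$ and $\sC^*N=0$. Put
\[
\sT p=N\big(\pi-\tfrac12(\tr\pi)g,\ \tfrac18e\big),\qquad
\Gamma(Y,\xi)=(\mathcal L_Yg,\ i_YF+d_A\xi),
\]
and let $\sU$ be the symmetric differential operator with
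\[
(\sU q,q)=\frac12\frac{d^2}{d\epsilon^2}\Big|_{\epsilon=0}\int N\,\mathcal V(g+\epsilon h,A+\epsilon a),\qquad q\in C_0^\infty .
\]
For $q=(0,a)$ this equals $2Q(a)$. The linearized Einstein-Yang-Mills equations are
\begin{equation}\label{lin}
\partial_tq=2\sT p+\Gamma(Y,\xi),\quad \partial_tp=-2\sU q-\sC^*u,\quad \sC q=0,\quad\Gamma^*p=0 .
\end{equation}
Here $u$, $Y$ and $\xi$ are the perturbations of the lapse, the shift and the electric potential.

Let $\cS$ be the space of smooth fields which vanish near $\partial\Sigma$ and belong to $L^2(dv_g)$ together with all their covariant derivatives.

\begin{definition}
A static solution is \emph{exponentially unstable} if \eqref{lin} has a smooth solution with values in $\cS$ and Cauchy data $(q,p)(0)=(q_0,0)$ such that, for some $c,\lambda>0$,
\[
(p(t),q_0)\ge ce^{\lambda t}\qquad\text{for all large }t .
\]
\end{definition}

This growth is not a gauge effect. An infinitesimal diffeomorphism or gauge transformation changes $p$ by a term $\sC^*v$. We have $(\sC^*v,q_0)=0$ if $v$ decays at infinity, and for every $v$ if $q_0\in C_0^\infty$.

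\subsection{Main results}
\begin{theorem}\label{T1}
Let $A$ be a static field of finite energy on the Schwarzschild exterior, with any compact connected gauge group.
\begin{enumerate}
\item If $A$ is a minimal monopole, it has the least energy on its bundle. Every smooth solution on that bundle whose energy exceeds this minimum by $\epsilon$ satisfies $\|E(t)\|_{L^2}^2+\|i_{\partial_x}F(t)\|_{L^2}^2\le\epsilon$ for all $t$.
\item Otherwise $A$ is nonlinearly unstable. There are $\epsilon_0>0$, a compact set $\mathcal K$, times $t_j$, and $a_j\in C_0^\infty$ with $\|a_j\|_{H^2}\to0$, such that the solution with initial connection $A+a_j$ and zero initial electric field satisfies $\|E_j(t_j)\|_{L^2(\mathcal K)}\ge\epsilon_0$.
\end{enumerate}
The norms are those of $\hat g$.
\end{theorem}

The next two theorems concern the coupled system.

\begin{theorem}\label{T2}
Let $(g,N)$ be the spacetime of a static solution, and suppose that it is invariant under rotations. Let $(g_j,N_j,A_j)$ be static solutions, with any compact connected gauge groups $G_j$, such that $(g_j,N_j)\to(g,N)$. Then for large $j$ the solution $(g_j,N_j,A_j)$ is bald or exponentially unstable.

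In particular, every static solution with a spherically symmetric metric is bald or exponentially unstable.
\end{theorem}

No symmetry is assumed for $g_j$ or $A_j$, and no convergence for $A_j$. The limit may be Schwarzschild or Reissner-Nordstr\"om, or a soliton or hairy black hole with strong self-gravitation.

\begin{theorem}\label{T3}
Let $(g,N,A)$ be a static solution and let $\Pi=\Sigma\cap\{y^3=0\}$. Suppose that the restriction of the adjoint bundle to $\Pi$ has a parallel section $\tau$ which does not extend to a parallel section over $\Sigma$. Then the solution is exponentially unstable.
\end{theorem}

\begin{corollary}\label{Cor}
Let $(g,N,A)$ be a static $SU(2)$ solution with $F\not\equiv0$. Suppose that the reflection in $\Pi$ lifts to a bundle automorphism which preserves the solution and is not $\pm1$ over $\Pi$. Then the solution is exponentially unstable. This applies to every nonvacuum static solution in the axially symmetric Ansatz of Kleihaus and Kunz, for every winding number and every horizon size.
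\end{corollary}

\begin{remark}
We do not settle the case of a self-gravitating solution which is far from spherical symmetry and has no plane as in Theorem \ref{T3}. Backgrounds with an electric field are not treated. For the coupled system, the instability we prove is linear.
\end{remark}

\section{Abstract setting}\label{S2}

\subsection{Abstract results}
\begin{proposition}\label{PA}
Let $A$ be a static field of finite energy on Schwarzschild. If $Q(a)<0$ for some $a\in C_0^\infty$, then the conclusion of Theorem \ref{T1}(2) holds.
\end{proposition}

\begin{proposition}\label{PB}
A static solution is exponentially unstable if there is $q_0\in\cS$ with $\sC q_0=0$ and $(\sU q_0,q_0)<0$. In particular, this is so if there is $a\in C_0^\infty$ with $Q(a)<0$ and $\<F,d_Aa\>=0$ pointwise.
\end{proposition}

The first proof uses the usual bootstrap from a dominant growing mode \cite{GS}. The second adapts the ideas of Laval, Mercier and Pellat \cite{LMP} and of Prabhu and Wald \cite{PW}, who treated vacuum black holes.

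\subsection{Proof of Proposition \ref{PA}}
All norms and adjoints refer to $\hat g$, which has bounded geometry. The energy of $A$ in a unit ball tends to zero as the center of the ball leaves every compact set. By Uhlenbeck's gauge theorem and interior estimates \cite{Uh}, $F$ and all its covariant derivatives therefore tend to zero at both ends.

\subsubsection{Spectral analysis}
Let $\mathcal A$ be the selfadjoint operator, with domain $H^2$, of the form $Q(a)+\|d_A^*a\|^2$. It is the Hodge Laplacian of $A$ plus a potential tending to zero. Hence $\sigma_{ess}(\mathcal A)\subset[0,\infty)$.

Let $Q(a)<0$ and put $\xi_\epsilon=(d_A^*d_A+\epsilon)^{-1}d_A^*a$. From
\[
\|d_A\xi_\epsilon\|^2+\epsilon\|\xi_\epsilon\|^2=(a,d_A\xi_\epsilon)
\]
we get $\epsilon\|\xi_\epsilon\|^2\le\|a\|^2$. So $d_A^*(a-d_A\xi_\epsilon)=\epsilon\xi_\epsilon\to0$ in $L^2$. By \eqref{gauge} and density, $Q(a-d_A\xi_\epsilon)=Q(a)$. The bottom of the spectrum of $\mathcal A$ is thus an eigenvalue $-\lambda^2<0$. Let $\varphi$ be an eigenform. It lies in every $H^k$. Testing its equation with $d_Ad_A^*\varphi$ gives $\|d_Ad_A^*\varphi\|^2=-\lambda^2\|d_A^*\varphi\|^2$, so that $d_A^*\varphi=0$.

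\subsubsection{The nonlinear equation}
Write the spacetime connection as $A+\alpha$ with $\alpha=\alpha_0dt+a$, and put $\Theta=\partial_t\alpha_0+d_A^*a$. We solve the spacetime equation
\begin{equation}\label{red}
d_{A+\alpha}^*F_{A+\alpha}+d_A\Theta=0 .
\end{equation}
It has the form $\partial_t^2\alpha+(d_A^*d_A\oplus\mathcal A)\alpha=\mathcal N$, where $\mathcal N$ is a sum of terms $\alpha\cdot\nabla_{t,y}\alpha$ and $\alpha^3$. Let $\Psi=(\alpha,\partial_t\alpha)$ and $X=H^2\times H^1$. By the Sobolev embeddings, $\mathcal N$ is locally Lipschitz from $X$ to $H^1$, and $\|\mathcal N\|_{H^1}\lesssim\|\Psi\|_X^2$ on the unit ball. Solutions with data in $C_0^\infty$ exist and are smooth as long as $\|\Psi\|_X$ stays bounded. By the spectral theorem, the linear group has norm $O(e^{\lambda t})$ on $X$.

Choose $\varphi_\delta\in C_0^\infty$ with $\|\varphi_\delta-\varphi\|_{H^2}\le\delta$, and take the data
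\[
\alpha_0=0,\quad a=\delta\varphi_\delta,\quad\partial_t\alpha_0=-\delta\,d_A^*\varphi_\delta,\quad\partial_ta=0 .
\]
At $t=0$ we have $\Theta=0$ and $E=0$. The Gauss constraint holds, so the time component of \eqref{red} gives $\partial_t\Theta=0$ there. Equation \eqref{red} also implies the wave equation $d_{A+\alpha}^*d_A\Theta=0$. Hence $\Theta\equiv0$, and $A+\alpha$ is a Yang-Mills field.

Put $\Psi_0=\delta(\cosh(\lambda t)\varphi,\lambda\sinh(\lambda t)\varphi)$. While $\|\Psi\|_X\le1$, Duhamel's formula gives
\[
\|\Psi-\Psi_0\|_X(t)\lesssim\delta^2e^{\lambda t}+\int_0^te^{\lambda(t-t')}\|\Psi(t')\|_X^2\,dt' .
\]
By continuity there are $C,\theta_0>0$, independent of $\delta$, such that $\|\Psi-\Psi_0\|_X\le C\delta^2e^{2\lambda t}$ as long as $\delta e^{\lambda t}\le\theta_0$. Let $\theta\le\theta_0$. At the time when $\delta e^{\lambda t}=\theta$ we have
\[
E=\partial_ta-d_A\alpha_0+[\alpha_0,a]=\tfrac12\lambda\theta\varphi+O_{L^2}(\theta^2+\delta).
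\]
It remains to fix $\mathcal K$ with $\|\varphi\|_{L^2(\mathcal K)}>0$, to fix $\theta$ small, and to let $\delta\to0$. \qed

\subsection{Proof of Proposition \ref{PB}}
All norms now refer to $g$.

\subsubsection{The kinetic energy}
We have
\begin{equation}\label{ids}
\sC\Gamma=0,\quad 2\sU\Gamma(Y,\xi)=-\sC^*(YN),\quad 2\sT\sC^*u=-\Gamma(N\nabla u-u\nabla N,0).
\end{equation}
The first two identities express the invariance of the equations $\mathcal V=0$ and $\sC^*N=0$ under bundle automorphisms. For the third, put $Y=N\nabla u-u\nabla N$ and $S=\nabla^2u-\frac uN\nabla^2N=\frac1{2N}\mathcal L_Yg$. Then
\begin{equation}\label{Cstar}
\sC^*u=\sC^*u-\tfrac uN\sC^*N=\big((\tr S)g-S,\ -4N^{-1}i_YF\big),
\end{equation}
and we apply $\sT$.

Let $\sK(p)=(\sT p,p)$ and $\cS_0=\{p\in\cS:\Gamma^*p=0\}$.

\begin{lemma}\label{LK}
Let $p\in\cS_0$, and let $q_0\in\cS$ satisfy $\sC q_0=0$. Then $\sK(p)\ge0$ and
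\[
|(p,q_0)|^2\le8\,\|N^{-1/2}q_0\|_{L^2}^2\,\sK(p).
\]
\end{lemma}

\begin{proof}
We first show that $(\Delta-|B|^2)C_0^\infty$ is dense in $L^2(N\,dv_g)$. Given $\phi\in C_0^\infty$, solve $(\Delta-|B|^2)u=\phi$ with $u=0$ on $\partial\Sigma$, $u=O(|y|^{-1})$ and $\nabla u=O(|y|^{-2})$. Cutting $u$ off at $|y|\sim j$ produces an error $O(j^{-3})$ in that region. Cutting it off by a function of $j^{-1}\log z$ produces an error $O(1/(jz))$ on $e^{-2j}\le z\le e^{-j}$, because $u=O(z)$. Both errors tend to zero in $L^2(N\,dv_g)$.

By \eqref{Cstar}, the first component of $\sC^*u$ has trace $2(\Delta-|B|^2)u$. We can thus choose $u_j\in C_0^\infty$ such that $p_j=(\pi_j,e_j)=p+\sC^*u_j$ satisfies $\int N(\tr\pi_j)^2\to0$. By \eqref{ids}, $\sK(p_j)=\sK(p)$. Hence $\limsup\int N|p_j|^2\le8\sK(p)$. Since $(p_j,q_0)=(p,q_0)$, the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\subsubsection{Exponential growth}
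In the de Donder and Lorenz gauges the linearized equations form a system of wave equations, and the gauge conditions propagate when the data satisfy the constraints. Solve this system with data $(q_0,0)$. As $\hat g$ is complete, the solution vanishes near $\partial\Sigma$ on bounded time intervals. Energy estimates then show that $q,p,u,Y,\xi$ take values in $\cS$. We may therefore integrate by parts freely. From \eqref{lin} and \eqref{ids} we obtain
\[
\sK(p)+(\sU q,q)=\mathcal E_0:=(\sU q_0,q_0)<0,\qquad \frac d{dt}(p,q)=4\sK(p)-2\mathcal E_0 .
\]

Let $\mathcal H$ be the Hilbert space obtained from $(\cS_0,\sK)$ by dividing out null vectors and completing. By Lemma \ref{LK} there is $w_0\in\mathcal H$ with $(p,q_0)=\<p,w_0\>_{\mathcal H}$ for all $p\in\cS_0$. Put
\[
w(t)=w_0+2\int_0^tp(t')\,dt',\qquad I(t)=\|w(t)\|_{\mathcal H}^2 .
\]
Integrating the first equation of \eqref{lin} gives $(p,q)=\<p,w\>_{\mathcal H}$. Therefore
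\[
I'=4(p,q),\qquad I''=16\sK(p)-8\mathcal E_0>0,\qquad (I')^2\le16\sK(p)I\le II'' .
\]
Since $I'(0)=0$, both $I'$ and $I$ are positive for $t>0$, and $I'/I$ is nondecreasing. Hence $I'(t)\ge ce^{2\lambda t}$ for $t\ge1$, with $2\lambda=I'(1)/I(1)$.

Finally, \eqref{lin} shows that $(p(t'),q(2t-t'))+(p(2t-t'),q(t'))$ does not depend on $t'$. Comparing $t'=0$ with $t'=t$ gives $(p(2t),q_0)=\frac12I'(t)$. This proves the first assertion. For the second, take $q_0=(0,a)$. \qed

\section{First application: variation along the magnetic field}\label{S3}

We use the variations $a=\chi\beta$ with $\chi\in C_0^\infty$. By \eqref{YM}, $d_Aa=d\chi\wedge\beta$. Since $\<\beta\wedge\beta\>=0$, we get
\begin{equation}\label{dec}
\<F,d_A(\chi\beta)\>=0\quad\text{pointwise}.
\end{equation}
Propositions \ref{PA} and \ref{PB} therefore apply as soon as $Q(\chi\beta)<0$.

Variations built from the curvature go back to Simons and to Bourguignon and Lawson \cite{BL}, see also \cite{St}. Related trial functions occur for spherically symmetric sphalerons \cite{BBMSV}. Han and Wen \cite{HW} recently applied the variation $i_VF$, with $V$ conformal, to warped products. Their growth conditions exclude the horizon end of \eqref{opt}.

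\subsection{A bound on the second variation}
Let $\Sigma'=\Si$ for a black hole and $\Sigma'=\R^3\setminus\{0\}$ for a soliton. Let $s$ be a $\hat g$-harmonic function without critical points which maps $\Sigma'$ properly onto an open interval $J$. Its gradient lines identify $\Sigma'$ with $J\times S$, where $S$ is a closed surface. The form $\mu=*_{\hat g}ds$ is closed and $i_{\partial_s}\mu=0$, so it is a fixed area form on $S$. With $P=|ds|_{\hat g}$ we can write
\[
\hat g=P^{-2}ds^2+P^{-1}\gamma,
\]
where $\gamma=\gamma_s$ is a metric on $S$ with area form $\mu$. Let $K$ be its Gauss curvature, and put $\sigma=P\gamma^{-1}$. In this subsection a dot denotes $\partial_s$, while $\nabla$, $\dv$, $\star$ and $|\cdot|$ refer to $(S,\gamma)$. For a smooth function $\zeta$ on $\Sigma'$ we define the tensor
\begin{equation}\label{W}
\cW_\zeta=2K\gamma^{-1}-\tfrac12\ddot\sigma-\nabla\log P\otimes\nabla\log P-\partial_s(\zeta\gamma^{-1})-P^{-1}\zeta^2\gamma^{-1}.
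\end{equation}
It does not involve the connection. We decompose $\beta=f\,ds+\omega$, with $\omega$ tangential.

\begin{proposition}\label{PQ}
For every static field and every $\chi\in C_0^\infty(J)$,
\begin{equation}\label{main}
Q(\chi\beta)\le-\iint\chi^2\,\cW_\zeta(\omega,\omega)\,\mu\,ds
+\iint(2\dot\chi^2\sigma+\chi\dot\chi\dot\sigma)(\omega,\omega)\,\mu\,ds .
\end{equation}
\end{proposition}

\begin{proof}
We use the gauge $A_s=0$ and write $D$ for the covariant exterior derivative on $S$. We have $F=f\mu-P^{-1}ds\wedge\star\omega$. Together with \eqref{YM} and the Bianchi identity this gives
\begin{equation}\label{sys}
\dot A=-P^{-1}\star\omega,\qquad D\omega=0,\qquad\dot\omega=Df,\qquad\dot f=-\dv(P^{-1}\omega).
\end{equation}
Put $c=2\<f,[\omega_1,\omega_2]\>$, computed in an oriented orthonormal frame of $\gamma$. Then $\<\beta\wedge[\beta\wedge\beta]\>=3c\,ds\wedge\mu$, so that
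\begin{equation}\label{Q1}
Q(\chi\beta)=\iint\big(\dot\chi^2\sigma(\omega,\omega)+3\chi^2c\big)\mu\,ds .
\end{equation}

We compute $\int_Sc\,\mu$ in two ways. Since $D\omega=0$, the Bochner formula on $S$ gives
\begin{equation}\label{c1}
\int_Sc=\int_S\big(|\dv\omega|^2-|\nabla\omega|^2-K|\omega|^2\big)\le\int_S\big(\tfrac12|\dv\omega|^2-K|\omega|^2\big).
\end{equation}
On the other hand, \eqref{sys} gives $\ddot\omega=D\dot f+[\dot A,f]$ and $\<[\dot A,f],P\omega\>=c$. We pair the first of these identities with $P\omega$, integrate by parts, and use
\[
\<\dv(P^{-1}\omega),\dv(P\omega)\>=|\dv\omega|^2-|\omega(\nabla\log P)|^2 .
\]
The result is
\begin{equation}\label{c2}
\int_Sc=\int_S\big(\sigma(\ddot\omega,\omega)-|\dv\omega|^2+|\omega(\nabla\log P)|^2\big).
\end{equation}
Adding \eqref{c2} to twice \eqref{c1} removes the divergence term:
\begin{equation}\label{c3}
3\int_Sc\le\int_S\big(\sigma(\ddot\omega,\omega)-2K|\omega|^2+|\omega(\nabla\log P)|^2\big).
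\end{equation}

Let $w=\chi\omega$. Two integrations by parts in $s$ give
\[
\iint\chi^2\sigma(\ddot\omega,\omega)=\iint\Big(-\sigma(\dot w,\dot w)+\tfrac12\ddot\sigma(w,w)+(\dot\chi^2\sigma+\chi\dot\chi\dot\sigma)(\omega,\omega)\Big).
\]
From $P|\dot w|^2\ge2\zeta\<w,\dot w\>-P^{-1}\zeta^2|w|^2$ we also get
\[
-\iint\sigma(\dot w,\dot w)\le\iint\big(\partial_s(\zeta\gamma^{-1})+P^{-1}\zeta^2\gamma^{-1}\big)(w,w).
\]
Inserting these two relations and \eqref{c3} into \eqref{Q1} proves \eqref{main}.
\end{proof}

\begin{definition}\label{good}
A static spacetime is \emph{good} if there are $s$ and $\zeta$ as above with the following properties.
\begin{enumerate}
\item $\cW_\zeta$ is positive definite on $\Sigma'$.
\item At infinity and at the horizon, $s$ has a finite limit $s_*$, and near each of these ends $P\lesssim|s-s_*|$ and $|\dot\sigma|\lesssim1$.
\item In the soliton case, near $y=0$ the function $s$ is comparable to $|y|^{-1}$, and $P\lesssim s^2$, $|\dot\sigma|\lesssim s$.
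\end{enumerate}
\end{definition}

\begin{corollary}\label{Cgood}
Let $A$ be a static field of finite energy on a good spacetime. Then either $Q(\chi\beta)<0$ for some $\chi\in C_0^\infty$, or $\dot A=0$ and $F=f\mu$ with $f$ parallel. In the soliton case the second alternative means $F=0$.
\end{corollary}

\begin{proof}
If $0\le\chi\le1$, the last term of \eqref{main} is at most
\[
\int\big(2|d\chi|_{\hat g}^2+|d\chi|_{\hat g}|\dot\sigma|\big)|\beta|_{\hat g}^2\,dv_{\hat g}.
\]
At infinity and at the horizon we cut off with a function of $j^{-1}\log|s-s_*|$. There $|d\chi|_{\hat g}=P|\dot\chi|\lesssim1/j$, so the contribution is $O(1/j)$. At the center of a soliton we cut off with a function of $s/j$. Since $\beta$ is bounded there, the contribution is again $O(1/j)$. Hence $Q(\chi\beta)<0$ for large $j$, unless $\omega\equiv0$.

If $\omega\equiv0$, then \eqref{sys} gives $\dot A=0$, $Df=0$ and $\dot f=0$. For a soliton, $\beta=f\,ds$ is bounded near $0$ and $ds$ is not, so $f=0$.
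\end{proof}

\subsection{Abelian fields}
We use two classical results. First, a Yang-Mills connection on the round sphere which does not minimize the functional on its bundle has a direction of negative second variation \cite{AB,BN}. Second, a static asymptotically flat Einstein-Maxwell black hole with nondegenerate horizon is a Schwarzschild or subextremal Reissner-Nordstr\"om solution \cite{Is,Ma}. The magnetic version of this theorem follows from the electric one by duality.

\begin{lemma}\label{Lab}
\begin{enumerate}
\item For a monopole which is not minimal, there is $a\in C_0^\infty$ with $Q(a)<0$ and $\<F,d_Aa\>=0$.
\item A static solution with $F=\mathsf F\otimes\tau$, where $\mathsf F$ is a real two-form and $\tau$ is parallel, is bald or exponentially unstable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f\mu$ be the curvature on $S^2$ and let $Q_{S^2}$ be the second variation there. It respects the parallel splitting of the adjoint bundle into $\ker\operatorname{ad}f$ and its orthogonal complement, and it is nonnegative on the first summand. So there is $a_0$ with values in the second summand and $Q_{S^2}(a_0)<0$. For $a=v(x)a_0$ we have $\<F,d_Aa\>=0$ and
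\[
Q(a)=\int_\R\big(v'^2\|a_0\|_{L^2(S^2)}^2+Pv^2Q_{S^2}(a_0)\big)dx .
\]
This is negative if $v$ is a sufficiently wide bump function.

(2) The solution solves the Einstein-Maxwell equations. For a black hole we apply the uniqueness theorem, part (1) and Proposition \ref{PB}. For a soliton, $\beta=d\psi\otimes\tau$ with $\psi$ harmonic for $\hat g$ and tending to a constant. Hence $F=0$. Then \eqref{EYM} gives $N=1$ and $\mathrm{Ric}=0$, so the solution is Minkowski space.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
By \eqref{opt}, the energy equals
\[
\|E\|_{L^2}^2+\|i_{\partial_x}F\|_{L^2}^2+\int_\R P(x)\,\mathrm{YM}\big(A|_{\{x\}\times S^2}\big)\,dx,
\]
where $\mathrm{YM}$ is the Yang-Mills functional of the unit sphere. This proves (1).

For (2) take $s=1/r$ and $\zeta=0$. Then $\gamma$ is the round metric and $P=s^2-2ms^3$, so
\[
\cW_0=\big(2-\tfrac12\ddot P\big)\gamma^{-1}=\Big(1+\frac{6m}r\Big)\gamma^{-1}.
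\]
The Schwarzschild spacetime is therefore good. By Corollary \ref{Cgood} and Lemma \ref{Lab}(1), $Q$ takes a negative value unless $A$ is a minimal monopole. Proposition \ref{PA} finishes the proof. \qed

\subsection{Study of $\cW_\zeta$ for a spherically symmetric metric}\label{Ssph}
\begin{proposition}\label{Psph}
If the spacetime of a static solution is invariant under rotations, it is good.
\end{proposition}

\begin{proof}
Write $g=r^2(d\ell^2+d\Omega^2)$ and ${}'=d/d\ell$. We use the variables of Breitenlohner, Forg\'acs and Maison \cite{BFM},
\[
\nu=(\log r)',\qquad k=(\log Nr)' .
\]
Let $\Lambda\ge0$ be $r^2$ times the squared norm of the part of $B$ tangent to the spheres. The equations \eqref{EYM} give
\begin{equation}\label{ode}
\nu'=\nu(k-\nu)-\Lambda,\qquad k'=1-k^2+\Lambda,\qquad2\nu'=1-\nu^2-r^2|B|^2 .
\end{equation}
It follows that
\[
(\nu/N)'\le0,\qquad\big(r(1-\nu^2)\big)'=r^3\nu|B|^2,\qquad\big(Nre^\ell(k-1)\big)'\ge0 .
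\]
At infinity $\nu\to1$. At a regular center $r\to0$, $\ell\to-\infty$ and $\nu,k\to1$. At a horizon $\nu\to0$ and $k\to+\infty$. The three relations therefore give, in turn,
\begin{equation}\label{ineq}
\nu>0,\qquad\nu\le1,\qquad k\ge1 .
\end{equation}

Put $n=N/r$, and define $s$ by $ds=-n\,d\ell$ and $s\to0$ at infinity. Then $s$ is $\hat g$-harmonic, $P=n^2$, and $\gamma$ is the round metric. Since $n'/n=k-2\nu$, the first two equations of \eqref{ode} give
\[
\tfrac12\ddot P=n''/n=1-3\nu'-3\nu(k-\nu).
\]
The term $\nu'$ has no sign, and we choose $\zeta=n(\frac32-3\nu)$ to cancel it. Indeed,
\[
-\dot\zeta=(k-2\nu)\big(\tfrac32-3\nu\big)-3\nu',\qquad P^{-1}\zeta^2=\big(\tfrac32-3\nu\big)^2,
\]
and \eqref{W} becomes
\begin{equation}\label{Wsph}
\cW_\zeta=\Big(\frac14+\frac32(k-1)+6\nu(1-\nu)\Big)\gamma^{-1}.
\end{equation}
By \eqref{ineq} this is at least $\frac14\gamma^{-1}$.

It remains to check (2) and (3) in Definition \ref{good}. We have $\dot P=-2n(k-2\nu)$. This is bounded near infinity and near the horizon, where $P\to0$ and $s$ has a finite limit. Near a center, $s$ and $n$ are both comparable to $1/r$.
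\end{proof}

\subsection{Proof of Theorem \ref{T2}}
The lower bound in \eqref{Wsph} is uniform, and it survives a perturbation of the geometry. We prove the following statement in the appendix.

\begin{proposition}\label{Ppert}
In the setting of Theorem \ref{T2}, the spacetime $(g_j,N_j)$ is good for large $j$.
\end{proposition}

For such $j$ we apply Corollary \ref{Cgood} to $A_j$. In the first alternative, the solution is exponentially unstable by \eqref{dec} and Proposition \ref{PB}. In the second, Lemma \ref{Lab}(2) applies. \qed

\section{Second application: twisting along a plane}\label{S4}

The idea is to cut the bundle along $\Pi$ and glue it back with the twist $\exp(\theta\tau)$. This does not change the energy density, but it makes the curvature discontinuous. As in Jacobi's argument for geodesics with a conjugate point, rounding the corner lowers the energy. The necessary cutoffs violate the constraint $\sC q=0$ slightly, so we first show how to repair it.

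All norms refer to $g$. Put $\varrho=|y-y_0|$, with $y_0=0$ for a black hole and $y_0=(0,0,-2)$ for a soliton. Let $[h]=\|\nabla h\|_{L^2}+\|\<y\>^{-1}h\|_{L^2}$.

\subsection{Solving the constraint}
\begin{lemma}\label{Lcon}
There are $R$ and $C$ with the following property. If $\phi\in C_0^\infty(\{\varrho>1\})$ and $\int N\phi\,dv_g=0$, then there is $h\in\cS$ with $\sC(h,0)=\phi$ and
\[
[h]\le C\|\phi\|_*,\qquad\|\phi\|_*=\|\varrho^2\phi\|_{L^2}+\|\nabla_{S^2}\phi\|_{L^2(\varrho\le R)} .
\]
\end{lemma}

The proof combines integration along curves, as in \cite{IMOT}, with a linear version of Bartnik's parabolic method \cite{Ba}.

\begin{proof}
Let $Z=\partial_\varrho$. On each ray we solve the linear ordinary differential system
\[
\nabla_ZV+(\dv Z)V=\psi Z,\qquad-\dv(\psi Z)+M\cdot h_1=\phi
\]
for a vector field $V$ and a function $\psi$, with zero data at $\varrho=1$. Here
\[
h_1=\tfrac12\big(Z\otimes V+V\otimes Z-\<Z,V\>g\big).
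\]
The tensor $h_1-(\tr h_1)g$ is the symmetric part of $Z\otimes V$, and antisymmetric tensors have zero double divergence. So \eqref{C} gives $\sC(h_1,0)=\phi$. The tensor $h_1$ vanishes near $\varrho=1$, and for a soliton we extend it by zero. Differentiating the system in the angles gives $\|h_1\|_{H^1(\varrho\le R)}\lesssim\|\phi\|_*$.

Now cut $h_1$ off between $\varrho=R-1$ and $\varrho=R$. It remains to solve $\sC(h_2,0)=\phi_2$, where $\phi_2\in C_0^\infty$ is supported in $\varrho\ge R-1$ and $\|\varrho^2\phi_2\|_{L^2}\lesssim\|\phi\|_*$. Since $\sC^*N=0$, we still have $\int N\phi_2=0$.

Let $\mathbf n$ be the unit normal of the spheres $\varrho=\mathrm{const}$, and $H$ their mean curvature. We try $h_2=\varrho^{-1}v\,\mathbf n\otimes\mathbf n$. Then
\[
\sC(h_2,0)=\dv\dv\big(\varrho^{-1}v\,(g-\mathbf n\otimes\mathbf n)\big)+M\cdot h_2 .
\]
The only term with a normal derivative of $v$ is $-H\,\mathbf n(\varrho^{-1}v)$. With $\ell=\log\varrho$, the equation becomes, by \eqref{AF},
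\[
2\partial_\ell v=\Delta_{S^2}v+e^{-\ell}\mathcal D_\ell v-(1+O(e^{-\ell}))\,e^{3\ell}\phi_2 .
\]
Here $\mathcal D_\ell$ is a second order operator on $S^2$ whose coefficients are bounded with all their derivatives. We fix $R$ so large that the equation is uniformly parabolic for $\varrho\ge R-2$, and solve it outwards from zero data. Multiplication by $(1-\Delta_{S^2})v$ gives, with norms on $S^2$,
\[
\partial_\ell\|v\|_{H^1}^2+c\|\nabla v\|_{H^1}^2\le Ce^{-\ell}\|v\|_{H^1}^2+Ce^{7\ell}\|\phi_2\|_{L^2}^2 .
\]
Gronwall's lemma and the equation yield
\[
\sup_\ell\|v\|_{H^1}^2+\int\|\partial_\ell v\|_{L^2}^2\,d\ell\lesssim\|\varrho^2\phi_2\|_{L^2(\Sigma)}^2 .
\]
This gives the required bound on $[h_2]$.

The same estimates at higher order show that $v$ is bounded in every $H^k(S^2)$. The first nonzero eigenvalue of $-\frac12\Delta_{S^2}$ is $1$. By Duhamel's formula, $v=v_\infty+O(\ell e^{-\ell})$ with all derivatives, for some constant $v_\infty$. Using $\sC^*N=0$ once more, we find
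\[
0=\int N\,\sC(h_2,0)=-\lim_{\varrho_1\to\infty}\int_{\varrho=\varrho_1}NH\varrho^{-1}v=-8\pi v_\infty .
\]
Hence $h_2=O(\varrho^{-2}\log\varrho)$ with all derivatives, and $h_2\in\cS$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\subsubsection{The twist creates a corner}
We claim that $[F,\tau]\ne0$ somewhere on $\Pi$. Suppose not. Near an interior point of $\Pi$, choose a trivialization along $\Pi$ in which $\tau$ is constant, and extend it by parallel transport along normal geodesics. On $\Pi$, both $A$ and its normal derivative take values in the centralizer of $\tau$. The Yang-Mills equation determines the higher normal derivatives from these by differentiation and Lie brackets. So the whole Taylor series of $A$ lies in the centralizer, and $\tau$ commutes with all covariant derivatives of $F$ at the point.

In harmonic coordinates and Coulomb gauge the static equations are elliptic, so the solution is analytic in $\Si$ \cite{Mo}. For an analytic connection, the values of $F$ and of its covariant derivatives at one point span the holonomy algebra \cite[Ch.~II, \S10]{KN}. Since $\Sigma$ is simply connected, $\tau$ extends to a parallel section. This contradicts the hypothesis.

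\subsubsection{An almost null direction}
We extend $\tau$ to a conical neighbourhood of $\Pi$ by parallel transport along the meridians of the spheres $|y|=\mathrm{const}$. Near the center of a soliton we use vertical lines instead. Gluing and cutting off, and using $|F|\lesssim\<y\>^{-2}$, we obtain a bounded smooth section $\xi$ on $\Sigma$ such that
\[
\xi=\tau\ \text{ and }\ d_A\xi=0\ \text{ at points of }\Pi,\qquad|d_A\xi|\lesssim\<y\>^{-1}.
\]
Write $d_A\xi=y^3\vartheta$ with $\vartheta$ smooth. Then $[F,\xi]=dy^3\wedge\vartheta+y^3d_A\vartheta$. Since $\<F,[F,\xi]\>=0$, we get
\begin{equation}\label{quad}
\<F,dy^3\wedge d_A\xi\>=-(y^3)^2\<F,d_A\vartheta\> .
\end{equation}

Let $\eta\in C_0^\infty$ and $a=\eta\,d_A\xi$. Subtracting $Q(d_A\xi,\eta b)=0$ from $Q(a,b)$ gives
\begin{equation}\label{Qab}
Q(a,b)=\int N\big(\<d\eta\wedge d_A\xi,d_Ab\>-\<[F,\xi],d\eta\wedge b\>\big),\qquad b\in C_0^\infty .
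\end{equation}
Since $d_Aa=\eta[F,\xi]+d\eta\wedge d_A\xi$, we have in particular
\begin{equation}\label{Qa}
Q(a)=\int N|d\eta\wedge d_A\xi|^2,\qquad\sC(0,a)=4\<F,d\eta\wedge d_A\xi\> .
\end{equation}

We take $\eta=\chi_j(\varrho)\,\kappa(y^3/\epsilon)$. Here $\kappa$ is a smooth step, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The function $\chi_j$ equals $1$ on $[1+e^{-j},j]$ and is supported in $[1+e^{-2j},2j]$. It satisfies $(\varrho-1)|\chi_j'|\lesssim1/j$ near $\varrho=1$ and $|\chi_j'|\lesssim1/j$ on $[j,2j]$. There are three contributions to $d\eta$ in \eqref{Qa}.

\begin{itemize}
\item \emph{The derivative of $\chi_j$ on $[j,2j]$.} The contribution to $d\eta\wedge d_A\xi$ is $O(j^{-2})$, and that to $\sC(0,a)$ is $O(j^{-4})$. They add $O(1/j)$ to $Q(a)$ and to $\|\sC(0,a)\|_*^2$.

\item \emph{The derivative of $\chi_j$ near $\varrho=1$.} This term occurs only for a black hole. Since $N\lesssim\varrho-1$, it adds $O(1/j)$ to $Q(a)$. The equation $d_A^*(NF)=0$ gives $i_{\nabla N}F=0$ on $\partial\Sigma$. So $\<F,d\varrho\wedge d_A\xi\>$ is $(\varrho-1)y^3$ times a smooth function. The contribution to $\sC(0,a)$ and to its angular gradient is therefore $O(1/j)$, uniformly in $\epsilon$.

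\item \emph{The derivative of the step.} It is supported in $0\le y^3\le\epsilon$. For fixed $j$, its contribution to $d\eta\wedge d_A\xi$ is bounded uniformly in $\epsilon$. By \eqref{quad}, so are its contributions to $\sC(0,a)$ and to the gradient of $\sC(0,a)$. All of them tend to zero in $L^2$ as $\epsilon\to0$.
\end{itemize}

Choosing $\epsilon=\epsilon_j$ small enough, we obtain $a_j\in C_0^\infty(\{\varrho>1\})$ with
\begin{equation}\label{aj}
Q(a_j)\to0,\qquad\|\sC(0,a_j)\|_*\to0,\qquad\|N^{1/2}d_Aa_j\|_{L^2}\le C .
\end{equation}
Let $\mathbf m=dy^3/|dy^3|$. For fixed $b\in C_0^\infty(\{\varrho>1\})$, formula \eqref{Qab} gives
\[
Q(a_j,b)\to-\int_\Pi N\<[F,\tau],\mathbf m\wedge b\> .
\]
On $\Pi$ we have $[F,\tau]=dy^3\wedge\vartheta\not\equiv0$. Taking for $b$ a suitable cutoff of $\vartheta$, we can arrange that this limit equals $-1$.

\subsubsection{Conclusion}
Since $\sC^*N=0$, Lemma \ref{Lcon} applies to $-\sC(0,a_j)$ and to $-\sC(0,b)$. We obtain $q_j=(h_j,a_j)$ and $\tilde q=(\tilde h,b)$ in $\cS\cap\ker\sC$, with $[h_j]\to0$.

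The definition of $\sU$, one integration by parts and \eqref{AF} give, for $q=(h,a)$ and $q'=(h',a')$ in $\cS$,
\[
|(\sU q,q')-2Q(a,a')|\lesssim[h][h']+[h]\,\|N^{1/2}d_Aa'\|_{L^2}+[h']\,\|N^{1/2}d_Aa\|_{L^2}.
\]
With \eqref{aj} we conclude that
\[
\big(\sU(q_j+\delta\tilde q),\,q_j+\delta\tilde q\big)\to-4\delta+\delta^2(\sU\tilde q,\tilde q),\qquad j\to\infty .
\]
The limit is negative for small $\delta>0$. For large $j$, Proposition \ref{PB} applies to $q_0=q_j+\delta\tilde q$. \qed

\subsection{Proof of Corollary \ref{Cor}}
Over $\Pi$ the automorphism is a parallel gauge transformation different from $\pm1$. Its traceless part is a nonzero parallel section $\tau$ of the adjoint bundle. If $\tau$ does not extend to $\Sigma$, Theorem \ref{T3} applies. If it does, then $F$ commutes with $\tau$, hence is proportional to it, and Lemma \ref{Lab}(2) applies. The solution is not bald, because bald $SU(2)$ solutions have $F=0$.

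Let $\tau_1,\tau_2,\tau_3$ be the standard basis of $su(2)$, and let $\varphi$ be the azimuthal angle. In the Ansatz of \cite{KK1,KK2,IKKW} the metric is invariant under $\varphi\mapsto-\varphi$, and
\[
A=\mathsf a\,(\tau_2\cos n\varphi-\tau_1\sin n\varphi)+\big(\mathsf u\,(\tau_1\cos n\varphi+\tau_2\sin n\varphi)+\mathsf v\,\tau_3\big)d\varphi .
\]
Here $n$ is the winding number, $\mathsf a$ is a one-form on the meridian half plane, and $\mathsf u,\mathsf v$ are functions on it. This connection is invariant under $\varphi\mapsto-\varphi$ combined with the constant gauge rotation $(\tau_1,\tau_2,\tau_3)\mapsto(-\tau_1,\tau_2,-\tau_3)$. After relabelling the coordinates, the mirror is $\Pi$. \qed

\appendix
\section{Proof of Proposition \ref{Ppert}}

Let $s$ and $\zeta$ be the functions of Section \ref{Ssph} for $(g,N)$. We construct solutions $s_j$ of
\begin{equation}\label{harm}
\dv_{g_j}(N_j^{-1}\nabla s_j)=0,
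\end{equation}
that is, $\hat g_j$-harmonic functions. We then check Definition \ref{good} for the pair $(s_j,\zeta)$, writing $\cW^j$ for the corresponding tensor \eqref{W}.

\subsection{Construction of $s_j$}
For a soliton, let $s_j$ be the decaying Green function of \eqref{harm} with pole at $0$ and flux $4\pi$. By uniform ellipticity, $0<s_j\le C/|y|$ \cite{LSW}. Interior estimates and the uniqueness of the Green function give $s_j\to s$ smoothly on compact subsets of $\Sigma'$.

For a black hole, we first pull back by diffeomorphisms tending to the identity, so that all the metrics have the same Gaussian coordinates in a collar of the horizon. There \eqref{harm} reads
\[
u_{zz}-z^{-1}u_z+zb_ju_z+\mathcal D_ju=0 .
\]
Here $\mathcal D_j$ is an elliptic operator in the angles with no zeroth order term. Its coefficients and $b_j$ converge smoothly as functions of $z^2$ and the angles.

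For large $C$, the function $z^2-Cz^4$ is a supersolution near $z=0$. The function $|y|^{-1}-|y|^{-3/2}$ is a supersolution near infinity. Both statements are uniform in $j$. We solve Dirichlet problems on an exhaustion of $\Si$, with value $0$ on the inner boundary and $1$ on the outer one. In the limit we obtain solutions $u_j$ with
\[
0<u_j<1,\qquad u_j\le Cz^2\ \text{ in the collar},\qquad1-u_j\le C/|y| .
\]
They are unique by the maximum principle.

The bounded function $v_j=u_j/z^2$ satisfies
\[
v_{zz}+3z^{-1}v_z+zb_jv_z+2b_jv+\mathcal D_jv=0 .
\]
If we regard $z$ as the radius in $\R^4$, this is an elliptic equation with smooth coefficients. The set $z=0$ has codimension four, so it is removable. Hence the $v_j$ are smooth functions of $z^2$ and the angles, with uniform bounds. By uniqueness they converge smoothly to the corresponding function $v$ for $(g,N)$. We have $v>0$ at $z=0$, because $ds=-Nr^{-2}dz$.

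We put $s_j=c_j(1-u_j)$, with $c_j$ chosen so that the flux is $4\pi$. Then $s_j\to s$ smoothly on compact sets. In both cases $s_j$ is a proper map from $\Sigma'$ onto an open interval.

\subsection{Infinity and the center}
Let $j\to\infty$ and $R\to\infty$, or $R\to0$ for a soliton. The rescaled optical metrics converge to a flat metric. The functions $Rs_j(R\,\cdot)$ subconverge smoothly on $\R^3\setminus\{0\}$ to a harmonic function which is bounded by $C/|y|$ and has flux $4\pi$. This determines the limit: it is the same multiple of $1/|y|$ as for $s$ itself.

The tensors $\gamma$ and $\cW_\zeta$ are invariant under the scaling $(\hat g,s,\zeta)\mapsto(R^{-2}\hat g,Rs,R\zeta)$. At infinity and at the center, \eqref{Wsph} tends to $\frac14\gamma^{-1}$. Hence there are fixed neighbourhoods of these ends in which, for large $j$, $ds_j\ne0$, $\cW^j>0$, and the bounds (2) and (3) of Definition \ref{good} hold.

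\subsection{The horizon}
In the collar we use $z^2$ and the angles as coordinates. Since $v>0$, the function $c_j-s_j$ is a smooth defining function of the boundary for large $j$. The objects
\[
\partial_{s_j}=\frac{\nabla s_j}{|\nabla s_j|^2},\qquad\frac{P_j}{z^2}=\frac{N_j|\nabla s_j|}{z^2},\qquad\gamma_j=\frac{P_j}{N_j^2}\,g_j\big|_{\{s_j=\mathrm{const}\}}
\]
are smooth up to the boundary and converge smoothly. The last two have positive limits. This gives (2) of Definition \ref{good}.

It also shows that all terms of \eqref{W} converge uniformly in the collar, except possibly $(\partial_{s_j}\zeta)\gamma_j^{-1}$. Since $\zeta$ depends only on $z$, we have $\partial_{s_j}\zeta=(1+o(1))\,\partial_s\zeta$ uniformly. Moreover $|\partial_s\zeta|\lesssim k$ in the collar. The total error is therefore $o(1)k$, while \eqref{Wsph} is at least $\frac14k\gamma^{-1}$. So $\cW^j>0$ in the collar for large $j$.

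On the remaining compact part of $\Sigma'$, smooth convergence gives $ds_j\ne0$ and $\cW^j>0$. \qed

\begin{thebibliography}{99}
\bibitem{AB} M. F. Atiyah, R. Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Phil. Trans. R. Soc. A 308 (1983).
\bibitem{Ba} R. Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. 37 (1993).
\bibitem{BM} R. Bartnik, J. McKinnon, \emph{Particlelike solutions of the Einstein-Yang-Mills equations}, Phys. Rev. Lett. 61 (1988).
\bibitem{Bi1} P. Bizo\'n, \emph{Colored black holes}, Phys. Rev. Lett. 64 (1990).
\bibitem{Bi2} P. Bizo\'n, \emph{Gravitating solitons and hairy black holes}, Acta Phys. Polon. B 25 (1994).
\bibitem{BRZ} P. Bizo\'n, A. Rostworowski, A. Zengino\u glu, \emph{Saddle-point dynamics of a Yang-Mills field on the exterior Schwarzschild spacetime}, Class. Quantum Grav. 27 (2010).
\bibitem{BBMSV} P. Boschung, O. Brodbeck, F. Moser, N. Straumann, M. Volkov, \emph{Instability of gravitating sphalerons}, arXiv:gr-qc/9402045.
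\bibitem{BL} J.-P. Bourguignon, H. B. Lawson, \emph{Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. 79 (1981).
\bibitem{BN} R. A. Brandt, F. Neri, \emph{Stability analysis for singular non-Abelian magnetic monopoles}, Nucl. Phys. B 161 (1979).
\bibitem{BFM} P. Breitenlohner, P. Forg\'acs, D. Maison, \emph{Static spherically symmetric solutions of the Einstein-Yang-Mills equations}, Comm. Math. Phys. 163 (1994).
\bibitem{BS} O. Brodbeck, N. Straumann, \emph{Instability proof for Einstein-Yang-Mills solitons and black holes with arbitrary gauge groups}, J. Math. Phys. 37 (1996), arXiv:gr-qc/9411058.
\bibitem{GS} Y. Guo, W. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995).
\bibitem{HH} D. H\"afner, C. Huneau, \emph{Instability of infinitely-many stationary solutions of the $SU(2)$ Yang-Mills fields on the exterior of the Schwarzschild black hole}, arXiv preprint (2016).
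\bibitem{HW} X. Han, Y. Wen, \emph{Nonexistence of weakly stable Yang-Mills fields}, arXiv:2601.17649.
\bibitem{IKKW} R. Ibadov, B. Kleihaus, J. Kunz, M. Wirschins, \emph{New black hole solutions with axial symmetry in Einstein-Yang-Mills theory}, arXiv:gr-qc/0507110.
\bibitem{IMOT} P. Isett, Y. Mao, S.-J. Oh, Z. Tao, \emph{Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I}, preprint (2025).
\bibitem{Is} W. Israel, \emph{Event horizons in static electrovac space-times}, Comm. Math. Phys. 8 (1968).
\bibitem{KK1} B. Kleihaus, J. Kunz, \emph{Static axially symmetric solutions of Einstein-Yang-Mills-dilaton theory}, Phys. Rev. Lett. 78 (1997).
\bibitem{KK2} B. Kleihaus, J. Kunz, \emph{Static black hole solutions with axial symmetry}, Phys. Rev. Lett. 79 (1997), arXiv:gr-qc/9704060.
\bibitem{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry I}, Interscience, 1963.
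\bibitem{LMP} G. Laval, C. Mercier, R. Pellat, \emph{Necessity of the energy principles for magnetostatic stability}, Nucl. Fusion 5 (1965).
\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).
\bibitem{Ma} A. K. M. Masood-ul-Alam, \emph{Uniqueness proof of static charged black holes revisited}, Class. Quantum Grav. 9 (1992).
\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958).
\bibitem{PW} K. Prabhu, R. M. Wald, \emph{Black hole instabilities and exponential growth}, Comm. Math. Phys. 340 (2015), arXiv:1501.02522.
\bibitem{SWY} J. Smoller, A. Wasserman, S.-T. Yau, \emph{Existence of black hole solutions for the Einstein-Yang/Mills equations}, Comm. Math. Phys. 154 (1993).
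\bibitem{St} M. Stern, \emph{Geometry of minimal energy Yang-Mills connections}, J. Differential Geom. 86 (2010), arXiv:0808.0667.
\bibitem{SZ} N. Straumann, Z.-H. Zhou, Phys. Lett. B 237 (1990), 353, and B 243 (1990), 33.
\bibitem{SW} D. Sudarsky, R. M. Wald, \emph{Extrema of mass, stationarity, and staticity, and solutions to the Einstein-Yang-Mills equations}, Phys. Rev. D 46 (1992).
\bibitem{Uh} K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields} and \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{VG} M. S. Volkov, D. V. Gal'tsov, \emph{Gravitating non-Abelian solitons and black holes with Yang-Mills fields}, Phys. Rep. 319 (1999), arXiv:hep-th/9810070.
\end{thebibliography}

\end{document}
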